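\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\CG}{{\mathbb C}G}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\lh}{{\mathfrak l}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Counting tempered eigenvectors]{Counting the tempered representations of a
cubulated hyperbolic group in which a group algebra element has a given eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube
complex, for instance the fundamental group of a closed hyperbolic surface or
3-manifold. We show that a matrix over $\CG$ with zero kernel in the regular
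representation has nonzero kernel in only finitely many irreducible tempered
representations, and that the dimensions of these kernels add up to at most a
constant times the degree of the matrix. This is a form of a conjecture that
Paschke made for free groups. Among virtually compact special groups it
characterizes hyperbolicity. We deduce that only finitely many irreducible tempered
representations have reduced cohomology in a degree where the $\ell^2$-Betti number
vanishes. We also show that when $G$ is torsion-free, no nonscalar normal element of
$\CG$ lies in a hyperfinite subfactor of the group von Neumann algebra.
\end{abstract}

\maketitle

\section{Statement of main result}\label{summary}

Let $G$ be a word hyperbolic group that acts properly and cocompactly on a CAT(0)
cube complex. Fix a vertex $o$, and for $g$ in $G$ let $|g|$ be the number of edges
in a shortest path from $o$ to $go$. Write a matrix over $\CG$ as a finite sum
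$Y = \sum_g Y_g \, g$, where the $Y_g$ are complex matrices of a common size, not
necessarily square, and put
$$\deg Y = \sum_g |g| \rank Y_g .$$
Suppose that $Y$ has zero kernel in the left regular representation. (If $G$ is
torsion-free, every nonzero element of $\CG$ qualifies.) Then
$$\sum_\pi \dim \ker \pi(Y) \ \leq \ C \deg Y ,$$
where $\pi$ runs over the equivalence classes of irreducible unitary representations
of $G$ weakly contained in the regular representation, and $C$ does not depend on
$Y$. When $Y$ belongs to $\CG$, it follows that the states of $C^*_r(G)$ vanishing
on $Y^*Y$ form the state space of a finite dimensional $C^*$-algebra.

\section{Introduction}\label{intro}

A unitary representation of $G$ is called \emph{tempered} if it is weakly contained
in the regular representation. Following \cite{Paschke2}, we call a state $\phi$ of
the reduced $C^*$-algebra $C^*_r(G)$ a \emph{reduced $\lambda$-eigenstate} for an
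element $Y$ of $\CG$ if $\phi((Y-\lambda)^*(Y-\lambda)) = 0$. The pure ones are the
vector states given by unit $\lambda$-eigenvectors of $Y$ in irreducible tempered
representations. A matrix over $\CG$ is \emph{$\ell^2$-injective} if it has zero
kernel in the left regular representation. A group is \emph{cubulated} if it acts
properly and cocompactly on a CAT(0) cube complex. We write $L(G)$ for the group von
Neumann algebra and $\| \cdot \|_2$ for the Hilbert--Schmidt norm.

A nonzero trigonometric polynomial has finitely many zeros on the circle, which is
the dual of ${\mathbb Z}$. Paschke conjectured in \cite{Paschke1} that this survives
in nonabelian free groups, even though their tempered duals admit no reasonable
parametrization: a nonzero element of the group algebra should have only finitely
many pure reduced $0$-eigenstates. He verified the conjecture for polynomials in one
generator, and for linear combinations of the generators at spectral values on the
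boundary of the spectrum \cite{Paschke1, Paschke2}. Kuhn and Steger
\cite{KuhnSteger1} verified it for symmetric nearest neighbor random walks at the
endpoints of the spectrum. These are the only cases we have found in the literature.
Behind the conjecture lies the harmonic analysis of Fig\`a-Talamanca, Picardello and
Steger \cite{FTP, FTS}, in which the regular representation of a free group is
decomposed into irreducibles indexed by the spectrum of a nearest neighbor operator.
One would like to know how far a single eigenvalue determines a tempered
representation when there is no tree and no formula for the resolvent.

Our main result, Theorem \ref{main}, says that for every cubulated hyperbolic group
it does so up to finitely many choices. The class of groups is large. Besides free
groups and hyperbolic surface groups, it contains the fundamental groups of all
closed hyperbolic 3-manifolds \cite{BergeronWise, KahnMarkovic}, finitely presented
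$C'(1/6)$ groups \cite{Wise}, hyperbolic Coxeter groups \cite{NibloReeves}, and
random groups at density less than $1/6$ \cite{OllivierWise}. The strong Atiyah
conjecture over ${\mathbb C}$ holds throughout the class \cite{Agol, Schreve,
Jaikin}, and this is why nonzero elements of $\CG$ are $\ell^2$-injective in the
torsion-free case.

The theorem counts linearly independent eigenvectors, whereas Paschke's conjecture
counts pure states. The two agree exactly when all the kernels have dimension at
most one. We do not take up the question of whether that is always so for free
groups. It is not always so for closed hyperbolic 3-manifold groups (Proposition
\ref{sphere}), so in our generality the conjecture has to be read as a statement
about dimensions. Hyperbolicity cannot be dropped either (Proposition
\ref{dichotomy}). Our method does not reach hyperbolic groups such as the infinite
ones with property (T).

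Section \ref{further} contains three applications. The first is a finiteness theorem
for tempered representations with reduced cohomology, of a kind familiar for
semisimple Lie groups. The second is that any normal element of $\CG$ without
eigenvalues decomposes the regular representation into pieces of bounded finite
length. The third is that every amenable subalgebra of $L(G)$ containing such an
element is of type I. Kadison asked whether every selfadjoint element of a
${\rm II}_1$ factor lies in a hyperfinite subfactor. Popa \cite{Popa} showed that
the real part of a generator of a free group does not, and Cameron, Fang,
Ravichandran and White \cite{CFRW} that the sum of the generators and their inverses
does not. We find that for torsion-free noncyclic $G$, every nonscalar selfadjoint
element of $\CG$ is a counterexample.

Here is the plan of the proof. As in the work of Kuhn and Steger, we pass to
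representations in which the functions on the boundary of $G$ also act. Each
half-space $\hh$ of the cube complex then gives a projection $P_\hh$. Let $\xi$ be
a vector annihilated by $\pi(Y)$, and consider the vectors $P_\hh \pi(x) \xi$ with
$xo$ outside $\hh$. The main step is to show that they all lie in the closed span of
those $P_\hh \pi(x) \xi$ for which $xo$ is near the hyperplane bounding $\hh$. To see
this we move away from $o$ and, at each hyperplane of a noncrossing family, discard
the part of $\xi$ that is orthogonal to that span. The discarded parts are square
summable, and together they form a vector annihilated by $Y$ in a multiple of the
regular representation. So nothing was discarded. A count of von Neumann dimensions
then bounds certain Hilbert--Schmidt norms in terms of $\deg Y$. In Section
\ref{counting} we magnify small pieces of the boundary to show that every
subrepresentation contributes a definite amount to these norms.

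The first step is modeled on the Wold decomposition. Playing the finite rank of an
operator across a cut against von Neumann dimension goes back to Linnell's proof of
the Atiyah conjecture for free groups \cite{Linnell}. The magnification step adapts
the theory of finitely correlated representations of Cuntz algebras
\cite{BJKW, DKS}, whose counterparts for free groups are the multiplicative
representations of \cite{KuhnSteger2}. The noncrossing families are supplied by
Agol's theorem \cite{Agol}. The remaining geometry is elementary and is collected in
the appendix.

\section{Boundary representations}\label{bdry}

There is nothing to prove for a finite group, so let $G$ be an infinite cubulated
hyperbolic group. Let $X$ be the vertex set of the cube complex, with the path metric
$d$ of the 1-skeleton. This graph is hyperbolic and has bounded valence. Let $\Omega$
be its Gromov boundary. Closures will be taken in the compact space
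$\overline{X} = X \cup \Omega$. For hyperbolic spaces we refer to \cite{BH}, and for
the following facts to \cite{Sageev}. Each edge crosses exactly one hyperplane, and
each hyperplane splits $X$ into two \emph{half-spaces} $\hh$ and $\hh^*$. A geodesic
crosses each hyperplane at most once. Hence half-spaces are convex, and $d(y,z)$ is
the number of hyperplanes between $y$ and $z$. We say that $\hh$ \emph{separates}
$y$ and $z$ if it contains exactly one of them. There are $2d(y,z)$ such
half-spaces.

By Agol's theorem \cite[Theorem 1.1]{Agol}, $G$ has a torsion-free subgroup $G_0$ of
finite index whose quotient complex is special in the sense of \cite{HaglundWise}.
We may take $G_0$ to be normal. All we need from specialness is that the hyperplanes
of the quotient are embedded, so that no hyperplane crosses one of its own
$G_0$-translates. In other words:
\begin{equation}\label{nested}
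\begin{minipage}{0.82\textwidth}
if two half-spaces in the same $G_0$-orbit both omit some vertex, then they are
disjoint or one contains the other.
\end{minipage}
\end{equation}
By cocompactness the number $q$ of $G_0$-orbits of half-spaces is finite.

The role of the cylinder sets of a free group will be played by the open sets
$$\Omega(\hh) = \Omega \setminus \overline{\hh^*} \ \subseteq \ \overline{\hh}.$$
They increase with $\hh$, and disjoint half-spaces give disjoint sets. We write
$\kk \ll \hh$ when $\overline{\kk}$ and $\overline{\hh^*}$ are disjoint. This implies
$\kk \subseteq \hh$.

Let $\cA$ be the reduced crossed product $C(\Omega) \rtimes_r G$. It is a separable
$C^*$-algebra containing $C^*_r(G)$. By a \emph{boundary representation} we mean a
unital $*$-representation $\pi$ of $\cA$ on a Hilbert space $H$. Fix one. Its
restriction to $C(\Omega)$ is given by a projection-valued measure, and we let
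$P_\hh$ be the projection assigned to $\Omega(\hh)$. Thus
$\pi(g) P_\hh \pi(g)^{-1} = P_{g\hh}$. Form the direct sum over all half-spaces
$$\cH = \bigoplus_\hh P_\hh H ,$$
and let $G$ act unitarily on it by $(g \cdot v)_{g\hh} = \pi(g) v_\hh$.

\begin{lem}\label{regular}
(a) The representation of $G$ on $\cH$ is contained in a multiple of the regular
representation.

\noindent (b) Let $W_\hh \subseteq P_\hh H$ be closed subspaces, with orthogonal
projections $E_\hh$. Suppose that $\bigoplus_\hh W_\hh$ is the closed linear span of
the $G$-orbits of $r$ vectors. Then
$$\| P_\kk E_\hh \|_2^2 \leq [G:G_0] \, r \quad \text{whenever } \kk \ll \hh .$$
\end{lem}

\begin{proof}
The space $\cH$ carries a covariant projection-valued measure on the set $Z$ of pairs
$(\hh,\omega)$ with $\omega \in \Omega(\hh)$. By Lemma \ref{chain}, $Z$ is the union
of the countably many sets $\{\hh\} \times \Omega(\kk)$ with $\kk \ll \hh$. List them
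as $Z_1, Z_2, \ldots$, beginning with any one we please. By Lemma \ref{wandering},
each $Z_i$ is disjoint from its translates by nontrivial elements of $G_0$. Therefore
the $G_0$-translates of the Borel set
$$\Delta = \bigcup_i \big( Z_i \setminus G_0 (Z_1 \cup \ldots \cup Z_{i-1}) \big)$$
partition $Z$. If $1_\Delta$ is the corresponding projection, we obtain
$\cH \cong \ell^2(G_0) \otimes 1_\Delta \cH$ as representations of $G_0$. A
representation of $G$ is contained in the one induced from its restriction to a
subgroup of finite index, so (a) follows.

For (b), take $Z_1 = \{\hh\} \times \Omega(\kk)$, and let $E$ be the projection of
$\cH$ on the direct sum of the given subspaces. Then $\| P_\kk E_\hh \|_2^2$ is at
most $\tr (1_\Delta E 1_\Delta)$, which is by definition the von Neumann dimension of
$E\cH$ over $G_0$. Now $E\cH$ is generated under $G_0$ by $[G:G_0] \, r$ vectors, and
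a cyclic subrepresentation of a multiple of $\ell^2(G_0)$ has dimension at most one.
\end{proof}

Next we describe the discarding procedure. Suppose that a projection
$D_\hh \leq P_\hh$ is given for each $\hh$. Let $y$ be a vertex outside $\hh$. Only
finitely many $G_0$-translates of $\hh$ contain $\hh$ and omit $y$, and by
\eqref{nested} they form a chain
$$\hh_1 \supsetneq \hh_2 \supsetneq \ldots \supsetneq \hh_n = \hh .$$
Call $n$ the \emph{depth} of $\hh$ as seen from $y$, and note that the chain for
$\hh_i$ is $\hh_1, \ldots, \hh_i$. Put
$$T(\hh,y) = D_{\hh_n} (1 - D_{\hh_{n-1}}) \cdots (1 - D_{\hh_1}) .$$
For $y$ in $\hh$, put $T(\hh,y) = 0$.

\begin{lem}\label{discard}
Let $v \in H$, and let $y$ and $z$ be vertices.

\noindent (a) We have $\sum_\hh \| T(\hh,y) v \|^2 \leq q \|v\|^2$.

\noindent (b) If $D_\kk v = 0$ for every half-space $\kk$ separating $y$ and $z$,
then $T(\hh,y) v = T(\hh,z) v$ for every $\hh$.
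\end{lem}

\begin{proof}
(a) Consider the half-spaces in one $G_0$-orbit that omit $y$. Two distinct ones of
the same depth cannot be nested, so they are disjoint and their $P$'s are orthogonal.
Hence the sum $D^{(n)}$ of the $D_\hh$ over those of depth $n$ is a projection.

Let $\hh_1, \ldots, \hh_n$ be the chain for $\hh$, and let $i < n$. The projection
$P_{\hh_i}$ dominates $D_{\hh_{i+1}}, \ldots, D_{\hh_n}$, so the product
$D_{\hh_n} (1 - D_{\hh_{n-1}}) \cdots (1 - D_{\hh_{i+1}})$ is unchanged when
multiplied on the right by $P_{\hh_i}$. Also
$P_{\hh_i} D^{(i)} = P_{\hh_i} D_{\hh_i}$. Replacing one factor at a time, we get
$$T(\hh,y) = D_\hh (1 - D^{(n-1)}) \cdots (1 - D^{(1)}) .$$
Set $v_0 = v$ and $v_n = (1 - D^{(n)}) v_{n-1}$. The half-spaces of depth $n$
contribute
$$\| D^{(n)} v_{n-1} \|^2 = \|v_{n-1}\|^2 - \|v_n\|^2$$
to our sum. Thus each of the $q$ orbits contributes at most $\|v\|^2$.

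(b) If $\hh$ contains both vertices, both sides vanish. If it contains only one, say
$z$, then every member of the chain seen from $y$ separates $y$ and $z$, and again
both sides vanish. Suppose it contains neither. The members of the chain seen from
$y$ that contain $z$ form an initial segment of that chain. Their factors act first,
and they fix $v$. The remaining factors come from the translates of $\hh$ that
contain $\hh$ and omit both $y$ and $z$, and this description is symmetric in $y$ and
$z$.
\end{proof}

Let $\xi = (\xi_1, \ldots, \xi_k)$ be a column of vectors in $H$. Operators on $H$
will be applied to columns entry by entry. Let $Q_\hh$ be the projection on the
closed linear span of
$$\{ P_\hh \pi(x) \xi_j : x \in G, \ xo \notin \hh, \ 1 \leq j \leq k \} .$$
Clearly $Q_\hh \leq P_\hh$ and $\pi(g) Q_\hh \pi(g)^{-1} = Q_{g\hh}$, and
\begin{equation}\label{absorb}
(P_\hh - Q_\hh) \pi(x) \xi_j = 0 \quad \text{when } xo \notin \hh .
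\end{equation}

\begin{prop}\label{hs}
Suppose that $\pi(Y) \xi = 0$, where $Y$ is an $\ell^2$-injective matrix over $\CG$
with $k$ columns. Then
$$\| P_\kk Q_\hh \|_2^2 \leq 2 [G:G_0] \deg Y \quad \text{whenever } \kk \ll \hh .$$
\end{prop}

\begin{proof}
Let $V_g \subseteq H$ be the span of the entries of the column $Y_g \xi$, so that
$\dim V_g \leq \rank Y_g$. Let $W_\hh$ be the closed linear span of the spaces
$$P_\hh \pi(xg) V_g \qquad (x, g \in G, \ \ \hh \text{ separates } xo \text{ and } xgo).$$
The subspace $\bigoplus_\hh W_\hh$ of $\cH$ is generated under $G$ by the spaces with
$x = 1$, each placed in its own summand. Since $2|g|$ half-spaces separate $o$ and
$go$, it is generated by at most $2 \deg Y$ vectors. Let $E_\hh$ be the projection on
$W_\hh$. By Lemma \ref{regular}(b), it is enough to prove that $Q_\hh \leq E_\hh$.

We use the operators $T(\hh,y)$ built from $D_\hh = P_\hh - E_\hh$. Because $G_0$ is
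normal, $G$ carries chains to chains, and so
$\pi(g) T(\hh,y) \pi(g)^{-1} = T(g\hh,gy)$. By Lemma \ref{discard}(a), the formula
$$\eta_\hh = T(\hh,o) \xi$$
defines a column $\eta$ of $k$ vectors in $\cH$. Its translates are given by
$$(g \cdot \eta)_\hh = \pi(g) T(g^{-1}\hh, o) \xi = T(\hh,go) \pi(g) \xi .$$
The entries of $\pi(g) Y_g \xi$ lie in $\pi(g) V_g$, so they are annihilated by
$D_\kk$ for every $\kk$ separating $o$ and $go$. Lemma \ref{discard}(b) now gives
$$\Big( \sum_g Y_g (g \cdot \eta) \Big)_\hh = \sum_g T(\hh,go) \pi(g) Y_g \xi
= T(\hh,o) \sum_g \pi(g) Y_g \xi = 0 .$$
Thus $Y$ annihilates $\eta$. By Lemma \ref{regular}(a) and $\ell^2$-injectivity,
$\eta = 0$. Translating, we have $T(\hh,xo) \pi(x) \xi = 0$ for all $\hh$ and all $x$
in $G$.

Suppose that $xo \notin \hh$, and let $\hh_1, \ldots, \hh_n$ be the chain for $\hh$
seen from $xo$. If $D_{\hh_1}, \ldots, D_{\hh_{i-1}}$ annihilate $\pi(x) \xi$, then
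$$D_{\hh_i} \pi(x) \xi = T(\hh_i, xo) \pi(x) \xi = 0 .$$
By induction $D_\hh \pi(x) \xi = 0$. This says that each $P_\hh \pi(x) \xi_j$ belongs
to $W_\hh$, so $Q_\hh \leq E_\hh$.
\end{proof}

\section{Counting eigenvectors}\label{counting}

We need to cover $\Omega$ at every scale by translates of finitely many
configurations. Lemma \ref{triples} provides an integer $R$ and a finite set $\cT$ of
triples of half-spaces $\kk \ll \hh \ll \lh$ for this purpose. For $m \geq 0$, let
$I_m$ be the finite set of all $(g, \kk, \hh, \lh)$ with
$$g \in G, \qquad (\kk,\hh,\lh) \in \cT, \qquad m - R \leq |g| \leq m + R,
\qquad o \notin g\lh .$$
That lemma says that the sets $\Omega(g\kk)$ indexed by $I_m$ cover $\Omega$. Lemma
\ref{shadows}, applied to $\overline{\hh}$ and $\overline{\lh^*}$, shows that the
larger sets $\Omega(g\hh)$ have bounded overlap. So there is a constant $M$ such that
\begin{equation}\label{cover}
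\sum_{I_m} P_{g\kk} \geq 1 \qquad \text{and} \qquad \sum_{I_m} P_{g\hh} \leq M
\end{equation}
for all $m$, in every boundary representation. The same lemma shows that as
$m \to \infty$ the half-spaces $g\hh$ eventually omit any given vertex, and the
oscillation of a given continuous function on $\Omega(g\hh)$ tends to zero, both
uniformly over $I_m$.

Say that the column $\xi$ is \emph{cyclic} if the vectors $\pi(a) \xi_j$, for $a$ in
$\cA$ and $1 \leq j \leq k$, span a dense subspace of $H$.

\begin{lem}\label{magnify}
If $\xi$ is cyclic, then for every $\zeta$ in $H$,
$$\lim_{m \to \infty} \ \sum_{I_m} \| (P_{g\hh} - Q_{g\hh}) \zeta \|^2 = 0 .$$
\end{lem}

\begin{proof}
The sum is at most $M \|\zeta\|^2$, so the vectors with this property form a closed
subspace. It therefore suffices to treat $\zeta = \pi(f) \pi(x) \xi_j$, where
$f \in C(\Omega)$ and $x \in G$. Let $\varepsilon > 0$. For large $m$, each of the
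half-spaces $g\hh$ omits $xo$, and $f$ is within $\varepsilon$ of some constant $c$
on $\Omega(g\hh)$. By \eqref{absorb},
$$\| (P_{g\hh} - Q_{g\hh}) \zeta \|
= \| (P_{g\hh} - Q_{g\hh}) \pi(f - c) \pi(x) \xi_j \|
\leq \varepsilon \| P_{g\hh} \pi(x) \xi_j \| .$$
The sum of the squares is at most $M \varepsilon^2 \|\xi_j\|^2$.
\end{proof}

Put $C = 4 M \, |\cT| \, [G:G_0]$.

\begin{prop}\label{length}
Let $Y$ be $\ell^2$-injective, and let $\pi$ be a boundary representation with a
cyclic column $\xi$ in the kernel of $\pi(Y)$. If $H_1, \ldots, H_N$ are nonzero,
mutually orthogonal, closed $\pi(\cA)$-invariant subspaces, then $N \leq C \deg Y$.
\end{prop}

\begin{proof}
Fix $i$ and a unit vector $\zeta$ in $H_i$. We have
$$P_{g\kk} Q_{g\hh} \zeta = P_{g\kk} \zeta - P_{g\kk} (P_{g\hh} - Q_{g\hh}) \zeta .$$
By \eqref{cover} and Lemma \ref{magnify}, it follows that for large $m$
$$\sum_{I_m} \| P_{g\kk} Q_{g\hh} \zeta \|^2 \ > \ \frac12 \ \geq \
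\frac{1}{2M} \sum_{I_m} \| P_{g\hh} \zeta \|^2 .$$
So some member of $I_m$ satisfies
$\| P_{g\kk} Q_{g\hh} \zeta \|^2 > \| P_{g\hh} \zeta \|^2 / (2M)$. As
$Q_{g\hh} = Q_{g\hh} P_{g\hh}$, the vector $P_{g\hh} \zeta$ is not zero, and
$$v_i = \frac{\pi(g)^{-1} P_{g\hh} \zeta}{\| P_{g\hh} \zeta \|}$$
is a unit vector with $\| P_\kk Q_\hh v_i \|^2 > 1/(2M)$ for one of the triples in
$\cT$. It lies in $H_i$ because $P_{g\hh} \in \pi(\cA)''$. The vectors
$v_1, \ldots, v_N$ are therefore orthonormal, and Proposition \ref{hs} gives
$$\frac{N}{2M} \ \leq \ \sum_{\cT} \sum_i \| P_\kk Q_\hh v_i \|^2 \ \leq \
\sum_{\cT} \| P_\kk Q_\hh \|_2^2 \ \leq \ 2 \, |\cT| \, [G:G_0] \deg Y .$$
This is the asserted bound.
\end{proof}

It remains to return from $\cA$ to $G$.

\begin{thm}\label{main}
Let $G$ be a cubulated hyperbolic group. There is a constant $C$ such that every
$\ell^2$-injective matrix $Y$ over $\CG$ satisfies
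$$\sum_\pi \dim \ker \pi(Y) \leq C \deg Y ,$$
the sum being over the equivalence classes of irreducible tempered representations
of $G$.
\end{thm}

\begin{proof}
A pure state of $C^*_r(G)$ extends to a pure state of $\cA$. Hence each irreducible
tempered representation of $G$ is contained in the restriction of an irreducible
boundary representation. Inequivalent ones contained in the same boundary
representation act on orthogonal subspaces. It is therefore enough to prove the
inequality with $\pi$ running over the irreducible boundary representations.

Let $\pi_1, \ldots, \pi_N$ be irreducible boundary representations, any two of which
are equal or inequivalent. Let $\xi^{(i)} \in \ker \pi_i(Y)$, and assume that the
columns belonging to any one representation are linearly independent. We must show
that $N \leq C \deg Y$. Put $\pi = \bigoplus_i \pi_i$ and
$\xi = \bigoplus_i \xi^{(i)}$. The commutant of $\pi$ consists of the scalar matrices
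$(t_{ii'})$ with $t_{ii'} = 0$ unless $\pi_i = \pi_{i'}$. If such a matrix annihilates
every entry of $\xi$, then $\sum_{i'} t_{ii'} \xi^{(i')} = 0$ for each $i$, so the
matrix is zero. Apply this to the projection on the orthogonal complement of the
invariant subspace generated by the entries of $\xi$. We conclude that $\xi$ is
cyclic, and Proposition \ref{length} finishes the proof.
\end{proof}

Since $|g|$ is at most a constant times the length of $g$ in any finite set of
generators, the theorem remains true when the degree is defined by word length.

\section{Further observations}\label{further}

We keep the assumption that $G$ is cubulated and hyperbolic until further notice.
Observe that $\deg (Y - \lambda) = \deg Y$ for $Y$ in $\CG$, so our bound is uniform
in the eigenvalue. We first describe all of the eigenstates.

\begin{prop}\label{face}
Let $Y \in \CG$, and suppose that $\lambda$ is not an eigenvalue of $Y$ on
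$\ell^2(G)$. Let $\pi_1, \ldots, \pi_r$ be the irreducible tempered representations in
which it is an eigenvalue, and $K_1, \ldots, K_r$ the eigenspaces. The reduced
$\lambda$-eigenstates for $Y$ are the functionals
$$a \mapsto \sum_i \tr (\pi_i(a) S_i) ,$$
where $S_i$ is a positive operator supported on $K_i$ and $\sum_i \tr S_i = 1$. The
state determines the $S_i$, and its cyclic representation is a direct sum of at most
$C \deg Y$ irreducible representations.
\end{prop}

\begin{proof}
By Theorem \ref{main}, the displayed functionals form a compact convex set of
$\lambda$-eigenstates, and this set contains all of the pure ones. The
$\lambda$-eigenstates form a weak$^*$ closed face of the state space, so by the
Krein--Milman theorem there are no others. The $S_i$ are unique because the image of
$C^*_r(G)$ under $\bigoplus_i \pi_i$ is $\sigma$-weakly dense in the algebra of block
diagonal operators. The cyclic representation contains $\pi_i$ with multiplicity
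$\rank S_i \leq \dim K_i$.
\end{proof}

Now let $Y$ be a normal element of $\CG$ with no eigenvalues on $\ell^2(G)$. For
torsion-free $G$, any nonscalar normal element will do. Right convolution by $Y$
commutes with the left regular representation. Diagonalizing it, we write that
representation as a direct integral $\int^\oplus \pi_\lambda \, d\mu(\lambda)$ over
the spectrum of $Y$. Left and right convolution by $Y$ agree on the cyclic vector
$\delta_1$, so almost every component of $\delta_1$ is a cyclic $\lambda$-eigenvector
for $\pi_\lambda(Y)$. By Proposition \ref{face}, \emph{almost every $\pi_\lambda$ is a
direct sum of at most $C \deg Y$ irreducible representations.} Up to finite
multiplicity, then, any such $Y$ yields a decomposition like those of
\cite{FTP, FTS}.

Allowing matrices in Theorem \ref{main} makes it applicable to reduced cohomology
$\overline{H}{}^j$, that is, to cocycles modulo the closure of the coboundaries.

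\begin{prop}\label{cohomology}
If the $j$th $\ell^2$-Betti number of $G$ vanishes, then
$$\sum_\pi \dim \overline{H}{}^j (G,\pi) < \infty ,$$
the sum being over the irreducible tempered representations of $G$.
\end{prop}

\begin{proof}
Since $G$ is hyperbolic, the trivial module has a resolution by finitely generated
free $\CG$-modules. The coboundary maps $d_j$ are then matrices over $\CG$. In any
unitary representation, $\overline{H}{}^j$ is isomorphic to the kernel of
$Y = d_j^* d_j + d_{j-1} d_{j-1}^*$. The hypothesis says that $Y$ is
$\ell^2$-injective.
\end{proof}

This applies in every degree to the fundamental group of a closed hyperbolic
3-manifold, all of whose $\ell^2$-Betti numbers vanish \cite{Luck}.

We turn to amenable subalgebras of $L(G)$. The idea is that the boundary
representations containing eigenvectors can be told apart by central sequences. We
use averages of the sort that occur in \cite{BaderMuchnik, BJKW, HKS}. For each
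triple in $\cT$, fix a continuous function $\theta : \overline{X} \to [0,1]$ that is
$1$ on $\lh^*$ and has support disjoint from $\overline{\hh}$. For a boundary
representation $\pi$ and $a$ in $\cA$, put
$$\sigma_n^\pi(a) = \frac1n \sum_{\cT} \sum_{|g| < n} \theta(g^{-1}o) \,
\pi(g) P_\kk \pi(a) P_\kk \pi(g)^{-1} \ \in \ \pi(\cA)'' .$$

\begin{lem}\label{central}
(a) The maps $\sigma_n^\pi$ are bounded uniformly in $n$ and $\pi$, and the commutator
$[\sigma_n^\pi(a), \pi(b)]$ tends to zero in norm for all $a, b$ in $\cA$.

\noindent (b) Let $\xi$ be a unit vector annihilated by some $\ell^2$-injective element
of $\CG$. Then the functionals $\langle \sigma_n^\pi(\cdot) \xi, \xi \rangle$, for
$n > 2R$, lie in a norm compact convex set of nonzero positive functionals of the form
$\tr (\pi(\cdot) S)$.
\end{lem}

\begin{proof}
(a) Fix a triple. By Lemma \ref{shadows}, applied to $\overline{\hh}$ and the support
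of $\theta$, there is a constant $M'$ such that for all $m$
$$\sum \{ P_{g\hh} : |g| = m, \ \theta(g^{-1}o) \neq 0 \} \leq M' .$$
If operators $A_g = P_{g\hh} A_g P_{g\hh}$ are summed over the same $g$, the
Cauchy--Schwarz inequality bounds the norm of the sum by $M' \max \|A_g\|$. This gives
boundedness. For $f$ in $C(\Omega)$, the commutator of $\pi(f)$ with the $g$th term
has the same form. Its norm is at most $2\|a\|$ times the oscillation of $f$ on
$\Omega(g\hh)$, which tends to zero as $|g| \to \infty$. This settles the case $b = f$.

Conjugating by $\pi(s)$, for $s$ in $G$, changes the coefficient $\theta(g^{-1}o)$ to
$\theta(g^{-1}so)$ and the range of summation to $|s^{-1}g| < n$. The overlap bound
still holds, with $(2|s|+2)M'$ in place of $M'$, for the $g$ at which either
coefficient is nonzero. The change of range affects at most $2|s|$ values of $|g|$.
The change of coefficient tends to zero as $|g| \to \infty$, because $\theta$ is
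continuous on $\overline{X}$ and $d(g^{-1}so, g^{-1}o) = |s|$. This settles the case
$b = s$, and the general case follows.

(b) When $\theta(g^{-1}o) \neq 0$, the vector $w_g = P_\hh \pi(g^{-1}) \xi$ is in the
range of $Q_\hh$. Our functional is therefore given by
$$S_n = \sum_\cT P_\kk Q_\hh \Phi_n Q_\hh P_\kk , \quad \text{where} \quad
\Phi_n = \frac1n \sum_{|g|<n} \theta(g^{-1}o) \, \langle \, \cdot \, , w_g \rangle w_g .$$
Here $\Phi_n \geq 0$, and $\tr \Phi_n \leq M'$ since $\|w_g\| = \|P_{g\hh} \xi\|$. The
operators $P_\kk Q_\hh$ are compact by Proposition \ref{hs}. Approximating them by
operators of finite rank, we see that the $S_n$ form a totally bounded set in the trace
norm. Their closed convex hull is thus compact. Finally, the sets $I_m$ with $m$ a
multiple of $2R+1$ are disjoint, so \eqref{cover} gives
$$\sigma_n^\pi(1) \geq \frac1n \Big\lfloor \frac{n}{2R+1} \Big\rfloor
\geq \frac{1}{4R+2} \qquad (n > 2R).$$
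Hence every member of that hull has trace at least $1/(4R+2)$.
\end{proof}

The device of evaluating a hypertrace on the boundary, with which the next proof
begins, is borrowed from Boutonnet and Carderi \cite{BoutonnetCarderi}.

\begin{thm}\label{amenable}
Let $Y$ be a normal element of $\CG$ with no eigenvalues on $\ell^2(G)$. Then every
amenable von Neumann subalgebra $\cB$ of $L(G)$ that contains $Y$ is of type I. In
particular, $Y$ lies in no hyperfinite subfactor of $L(G)$.
\end{thm}

\begin{proof}
Since $\cB$ is injective, the trace-preserving expectation of $L(G)$ on $\cB$ extends
to a conditional expectation $\Psi$ of $B(\ell^2(G))$ on $\cB$. Let $\tau$ be the trace
and $\psi = \tau \circ \Psi$. Then $\psi$ extends $\tau$, and $\psi(bA) = \psi(Ab)$ for
$b$ in $\cB$ and all operators $A$. Let $\zeta$ be the cyclic vector in the
representation associated with $\psi$. The formula $\rho(b) A \zeta = A b \zeta$ defines
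a $*$-antirepresentation of $\cB$ commuting with that representation. It is normal,
because $\langle \rho(b) A\zeta, A\zeta \rangle = \tau(\Psi(A^*A) b)$.

Fix $\omega$ in $\Omega$, and represent $\cA$ on $\ell^2(G)$ by letting $G$ act by left
translation and $f$ in $C(\Omega)$ by multiplication by $x \mapsto f(x\omega)$. Let
$\pi$ be the resulting boundary representation on the closure $H$ of $\cA \zeta$. This
separable space contains $L(G) \zeta$, so it is invariant under $\rho$. Restricting
$\rho$ to $H$, we obtain an anti-isomorphism of $\cB$ with a von Neumann subalgebra of
$\pi(\cA)'$. Moreover $\pi(Y) \zeta = \rho(Y) \zeta$.

\smallskip

\underline{Claim} \ The algebra $\pi(\cA)'$ is of type I.

\underline{Proof of Claim} \ Choose a maximal abelian $*$-subalgebra of $\pi(\cA)'$
containing the normal operator $\rho(Y)$. It gives a decomposition
$\pi = \int^\oplus \pi_t \, d\nu(t)$ into irreducible representations
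\cite[Chapter 8]{Dixmier}, in which $\rho(Y)$ is multiplication by a function
$\lambda(t)$. Since $\zeta$ is cyclic, we may normalize $\nu$ so that the components
$\zeta_t$ are unit vectors. For almost all $t$, the vector $\zeta_t$ is annihilated by
the $\ell^2$-injective element $Y - \lambda(t)$.

By Lemma \ref{central}(a), there is a subsequence along which $\sigma_n^\pi(a)$
converges weakly for every $a$, and the limit $\sigma(a)$ lies in the center of
$\pi(\cA)'$. Regard $\sigma(a)$ as a function of $t$. The operator $\sigma_n^\pi(a)$ is
the direct integral of the $\sigma_n^{\pi_t}(a)$, so along the subsequence the functions
$$t \mapsto \langle \sigma_n^{\pi_t}(a) \zeta_t, \zeta_t \rangle$$
converge weakly in $L^2(\nu)$ to $\sigma(a)$. By Mazur's theorem, one sequence of convex
combinations of them converges almost everywhere for all $a$ in a countable dense subset
of $\cA$. By Lemma \ref{central}(b), for almost every $t$ there is then a nonzero
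positive functional $\phi_t = \tr(\pi_t(\cdot) S_t)$ such that
$\phi_t(a) = \sigma(a)(t)$ for these $a$.

The cyclic representation of $\phi_t$ is a multiple of $\pi_t$, so $\phi_t$ determines
$\pi_t$ up to equivalence. On the other hand the $\sigma(a)$ are central, so $\phi_t$ is
constant on the fibers of the central decomposition of $\pi$. Almost every factor
representation in that decomposition is thus a direct integral of mutually equivalent
irreducible representations. By \cite[8.1.7]{Dixmier} it is a multiple of one of them.
This proves the claim.

\smallskip

The vector $\zeta$ defines a faithful normal state on $\pi(\cA)'$, and $\rho(\cB)$ lies
in the centralizer of this state. Indeed, given $b$ in $\cB$, choose $b_i$ in $\CG$
converging to $b$ in $\ell^2(G)$. Then for $A$ in $\pi(\cA)'$,
$$\langle A \rho(b) \zeta, \zeta \rangle = \lim_i \langle A \pi(b_i) \zeta, \zeta \rangle
= \lim_i \langle A \zeta, \pi(b_i^*) \zeta \rangle
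= \langle \rho(b) A \zeta, \zeta \rangle .$$
On a type I factor, the centralizer of a faithful normal state is the commutant of an
injective positive trace class operator, which is a product of matrix algebras. By the
claim, our centralizer is therefore finite and of type I. The same is then true of its
von Neumann subalgebra $\rho(\cB)$, and hence of $\cB$. Finally, $Y$ lies in no finite
dimensional subfactor, since it has no eigenvalues.
\end{proof}

We conclude with the limits of Theorem \ref{main}. The linear dependence on the degree
is best possible. If $g$ has infinite order and $z^n = 1$, the character $g \mapsto z$ of
the subgroup generated by $g$ extends to a pure state of $C^*_r(G)$. So the sum in the
theorem is at least $n$ for $Y = g^n - 1$, while $\deg Y \leq n |g|$. The same idea shows
that hyperbolicity is needed.

\begin{prop}\label{dichotomy}
Let $G$ be a group with a finite index subgroup that is the fundamental group of a compact
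special cube complex. Then $G$ is hyperbolic if and only if
$\sum_\pi \dim \ker \pi(Y)$ is finite for every $\ell^2$-injective $Y$ in $\CG$.
\end{prop}

\begin{proof}
A hyperbolic group with a cubulated subgroup of finite index is cubulated. (The boundary
criterion of \cite{BergeronWise} applies to the hyperplane stabilizers of the subgroup.)
So one implication is Theorem \ref{main}. If $G$ is not hyperbolic, it contains a copy of
${\mathbb Z}^2$ \cite{Genevois}, with generators $a$ and $b$ say. The element $a - 1$ is
$\ell^2$-injective. For each $z$ on the unit circle, extending a character of
${\mathbb Z}^2$ gives an irreducible tempered representation with a unit vector $\xi$ such
that $\pi(a) \xi = \xi$ and $\pi(b) \xi = z \xi$. Vectors in the same representation with
different $z$ are orthogonal, so the sum for $a - 1$ is infinite.
\end{proof}

Lastly, finite dimensionality cannot be improved to finiteness of the set of pure states.

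\begin{prop}\label{sphere}
There is a closed hyperbolic 3-manifold whose fundamental group $G$ has a nonzero $Y$ in
$\CG$ with infinitely many pure reduced $0$-eigenstates.
\end{prop}

\begin{proof}
Take a hyperbolic Dehn filling of the figure-eight knot complement. The knot group is
generated by two meridians, so $G$ is generated by two conjugate elements $a$ and
$b = sas^{-1}$. As $G$ is not free, its Cayley graph on these generators carries a nonzero
1-cycle. That is, $p_1(a-1) + p_2(b-1) = 0$ for some $p_1, p_2$ in $\CG$ not both zero. Put
$$Y = p_1(a-1) = -p_2(b-1) .$$
This is not zero, since $a$ and $b$ have infinite order. Let $\Gamma$ be the maximal cyclic
subgroup containing $a$. It is amenable and equal to its own commensurator, so the
representation of $G$ on $\ell^2(G/\Gamma)$ is tempered and irreducible \cite{Mackey}. We
have $s \notin \Gamma$ because $G$ is not cyclic. Now $Y$ annihilates the independent vectors
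$\delta_\Gamma$ and $\delta_{s\Gamma}$, which are fixed by $a$ and $b$ respectively. The lines
in their span give distinct pure $0$-eigenstates.
\end{proof}

\section{Appendix --- half-spaces}\label{halfspaces}

Here we prove the geometric lemmas used above, in the notation of Section \ref{bdry}. Let
$\delta$ be a positive integer such that each vertex on a side of a geodesic triangle is
within $\delta$ of a vertex on another side. The same then holds for quadrilaterals, with
$2\delta$ in place of $\delta$.

\begin{lem}\label{chain}
There is an integer $L$ with the following property. For every geodesic ray $\gamma$, with
endpoint $\omega$, there are half-spaces $\hh_0 \gg \hh_1 \gg \ldots$ such that
$\omega \in \Omega(\hh_j)$, and $\gamma$ passes from $\hh_j^*$ into $\hh_j$ between the times
$jL$ and $(j+1)L$. If $\omega \in \Omega(\hh)$, then $\hh_j \ll \hh$ for large $j$.
\end{lem}

\begin{proof}
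Let $B(y)$ be the ball of radius $2\delta$ about $y$. It is connected and has a bounded number
of edges, so the number of hyperplanes that cut it in two is at most some constant $L_0$. Put
$L = 2L_0 + 1$ and $y_j = \gamma(jL)$. Among the $L$ hyperplanes between $y_j$ and $y_{j+1}$,
choose one that cuts neither $B(y_j)$ nor $B(y_{j+1})$. Let $\hh_j$ be its side containing
$y_{j+1}$. Then $B(y_{j+1})$ misses both $\hh_j^*$ and $\hh_{j+1}$.

Take $y$ in $\hh_j^*$ and $z$ in $\hh_{j+1}$, and consider a quadrilateral with corners
$y, y_j, y_{j+2}, z$, one of whose sides lies along $\gamma$. By convexity, the sides
$[y,y_j]$ and $[y_{j+2},z]$ miss $B(y_{j+1})$. Hence every geodesic from $y$ to $z$ meets
$B(y_{j+1})$. In particular $y \neq z$, and the Gromov product of $y$ and $z$ at $y_{j+1}$ is
at most $2\delta$. This shows that $\hh_{j+1} \ll \hh_j$. Since
$\omega \in \overline{\hh_{j+1}}$, we get $\omega \in \Omega(\hh_j)$.

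Taking $y = \gamma(0)$, we see that every geodesic from $\gamma(0)$ to $\hh_{j+1}$ meets
$B(y_{j+1})$. So any neighborhood of $\omega$ contains $\overline{\hh_j}$ for large $j$. Apply
this to the complement of $\overline{\hh^*}$ to obtain the last assertion.
\end{proof}

\begin{lem}\label{wandering}
Let $\kk \ll \hh$, and let $g$ be a nontrivial element of $G_0$ with $g\hh = \hh$. Then $\kk$
and $g\kk$ are disjoint.
\end{lem}

\begin{proof}
Both half-spaces omit $\hh^*$. If they met, \eqref{nested} would give $g\kk \subseteq \kk$,
after replacing $g$ by its inverse if necessary. Take $y$ in $\hh^*$ and $z$ in $\kk$. Then
$g^n y \in \hh^*$ and $g^n z \in \kk$ for all $n \geq 0$. Since $g$ has infinite order, these
two sequences go to infinity at a constant distance from one another. They therefore have a
common limit point in $\Omega$, contrary to $\kk \ll \hh$.
\end{proof}

\begin{lem}\label{triples}
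There are an integer $R$ and a finite set $\cT$ of triples $\kk \ll \hh \ll \lh$ with the
following property. For every $\omega$ in $\Omega$ and every integer $m \geq 0$, some $g$ in
$G$ and some triple in $\cT$ satisfy
$$m - R \leq |g| \leq m + R, \qquad \omega \in \Omega(g\kk), \qquad o \notin g\lh .$$
\end{lem}

\begin{proof}
Choose $R$ so that every vertex is within $R$ of the orbit of $o$. Let $\cT$ consist of the
triples $\kk \ll \hh \ll \lh$ whose three hyperplanes all cut the ball of radius $R + 3L$
about $o$. Let $\gamma$ be a geodesic ray from $o$ to $\omega$, and apply Lemma \ref{chain} to
the part of it that starts at $\gamma(m)$. This gives $\hh_2 \ll \hh_1 \ll \hh_0$ with
$\omega \in \Omega(\hh_2)$. We have $o \notin \hh_0$ because $\gamma$ crosses no hyperplane
twice. Choose $g$ with $d(go, \gamma(m)) \leq R$. Then
$(g^{-1}\hh_2, g^{-1}\hh_1, g^{-1}\hh_0)$ belongs to $\cT$.
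\end{proof}

\begin{lem}\label{shadows}
Let $F$ and $F'$ be disjoint closed subsets of $\overline{X}$, and let
$$J_m = \{ g \in G : |g| = m, \ o \in gF' \} .$$
The number of $g$ in $J_m$ for which $gF$ contains a given point of $\Omega$ is bounded
independently of the point and of $m$. A given vertex lies in none of these sets $gF$ when $m$
is large. For $f$ in $C(\Omega)$, the oscillation of $f$ on $gF \cap \Omega$ tends to zero as
$m \to \infty$, uniformly over $J_m$.
\end{lem}

\begin{proof}
Since $F$ and $F'$ are disjoint and compact, there is an $r$ such that every geodesic from a
vertex of $F'$ to a point of $F$ passes within $r$ of $o$. For $g$ in $J_m$, every geodesic from
$o$ to a point of $gF$ then passes within $r$ of $go$. Fix a ray $\gamma$ from $o$ to $\omega$.
If $\omega \in gF$, we get $d(go,\gamma(m)) \leq 2r$, which leaves boundedly many choices for
$g$. If a vertex $y$ lies in $gF$, we get $m \leq d(o,y) + r$. Finally, any two points of
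$gF \cap \Omega$ have Gromov product at $o$ at least $m$ minus a constant, and $f$ is uniformly
continuous.
\end{proof}

\end{document}
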